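\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Sign}{Sign}

\title[$L$-classes and continuous circle actions]{On the localization of $L$-classes and higher signatures for continuous circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the fixed point formula for $L$-classes and higher signatures for an arbitrary continuous circle action on a closed oriented topological manifold $M$. No local linearity or tameness is assumed, and the fixed point set $F$ need not be a manifold. We attach homology $L$-classes to compact oriented cohomology manifolds and show that the classes of $M$ and $F$ have the same image in the orbit space. It follows that, when $M$ is connected and $F$ is nonempty, $M$ and $F$ have the same higher signatures for every fundamental group. We also show that the equivariant higher signatures are rigid. The proof identifies the $L$-class of $F$ with twisted signatures of finite Borel constructions, and then varies the speed of the action.
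\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Atiyah--Singer \cite{AS} and Atiyah--Hirzebruch \cite{AH} showed that a smooth action of the circle $T$ on a closed oriented manifold $M$ satisfies
\begin{equation}\label{classical}
\Sign(M)=\Sign(F),
\end{equation}
where $F$ is the suitably oriented fixed point set. The signature is the degree zero part of the homology $L$-class $L_*(M)=L(M)\cap[M]$, and in the smooth case (\ref{classical}) extends to all degrees:
\begin{equation}\label{formula}
\pi_*L_*(M)=\pi_*L_*(F)\in H_*(M/T,\Q).
\end{equation}
Here $\pi:M\to M/T$ is the orbit map. Since $L_*(M)$ is a topological invariant by Novikov's theorem, one is led to the following problem.

\begin{problem}\label{problem}
Does (\ref{formula}) hold for every continuous circle action on a closed oriented topological manifold?
\end{problem}

The consequences of (\ref{formula}) for higher signatures, and related vanishing theorems, go back to Browder--Hsiang \cite{BH} and Weinberger \cite{W}. Rosenberg--Weinberger treated higher equivariant signatures by index theory, for smooth actions in \cite{RW1} and for Lipschitz actions in \cite{RW2}. Equivariant signature classes of singular spaces were constructed by Cappell--Shaneson--Weinberger \cite{CSW} under regularity conditions on the fixed point sets. Recently Banagl \cite{Ba} treated simplicial actions of finite groups, and Banagl--Leichtnam--Piazza \cite{BLP} treated smoothly stratified actions. For continuous circle actions, the degree zero formula (\ref{classical}) is due to Kawakubo--Raymond \cite{KR}; see also \cite{CS,AP}. To our knowledge, (\ref{formula}) has not been proved in positive degrees without a regularity assumption.

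There are two difficulties. First, $F$ need not be a manifold, so the right side of (\ref{formula}) has to be defined. For example, collapse a noncellular arc in a chart of a manifold $N$ to a point. The quotient $N'$ is not a manifold, but $N'\times S^2$ is one \cite{AC}, and rotation of $S^2$ fixes two copies of $N'$. In general one only knows that $F$ is a cohomology manifold. Second, $L$-classes record the signatures of transverse preimages of points under maps to spheres, and for a continuous action one cannot expect such preimages to be invariant. This second difficulty remains when $F$ is a manifold.

We solve Problem \ref{problem} as follows.

\begin{theorem}\label{introclass}
One can assign to every compact oriented finite-dimensional real cohomology manifold $X$ a class $L_*(X)\in H_*(X,\Q)$. It is preserved by orientation-preserving homeomorphisms, and it equals $L(X)\cap[X]$ when $X$ is a topological manifold.
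\end{theorem}

\begin{theorem}\label{intromain}
Let $T$ act continuously on a closed oriented topological manifold $M$. Give the fixed point set $F$ the orientation of Definition \ref{orientation}. Then
\[
\pi_*L_*(M)=\pi_*L_*(F)\in H_*(M/T,\Q).
\]
\end{theorem}

The construction in Theorem \ref{introclass} uses auxiliary choices, made once and for all. Theorem \ref{intromain} holds for every such choice. We do not prove that $L_*(X)$ itself is independent of the choices when $X$ is not a manifold, nor do we compare it with the classes obtained from controlled topology for more regular spaces \cite{CSW}.

\begin{corollary}\label{introhigher}
In Theorem \ref{intromain}, assume that $M$ is connected and $F\neq\emptyset$. For every discrete group $\Gamma$ and every map $c:M\to B\Gamma$,
\[
c_*L_*(M)=c_*L_*(F)\in H_*(B\Gamma,\Q).
\]
In particular, the higher signatures of $M$ depend only on the oriented space $F$ and the homotopy class of $c|_F$.
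\end{corollary}

No case of the Novikov conjecture is assumed here. Our argument also gives rigidity. Let $p:ET\times_TM\to BT$ be the Borel construction, and let $L^T(M)$ be the $L$-class of its vertical tangent microbundle.

\begin{theorem}\label{introrigid}
Under the assumptions of Theorem \ref{intromain}, for every $x\in H^*(M/T,\Q)$ the power series $p_!(L^T(M)\cup x)\in\Q[[t]]$ is constant.
\end{theorem}

Let us describe the proof. Novikov \cite{N} observed that the signature of a hypersurface can be read from the cohomology ring of a neighborhood of it. Gromov \cite{G} combined this with flat bundles over a product of surfaces to prove the topological invariance of $L$-classes; see also \cite{R}. In Section \ref{comparison} we check that their construction needs only Poincar\'e duality, and obtain Theorem \ref{introclass} by Thom's method \cite{T}. The construction involves preimages of open sets only, and these are invariant whenever the map to the sphere is. In Section \ref{localization} we therefore apply Borel's localization theorem, as is done for the ordinary signature in \cite{CS,AP}. It shows that the pairing of $L_*(F)$ with a class from $M/T$ is a characteristic number of a bundle over $\CP^j$ with fiber $M$. In Section \ref{orbit} we run the action $\lambda$ times as fast. This does not change $F$, whereas the characteristic number is a polynomial in $\lambda$. The polynomial must be constant, and both Theorem \ref{intromain} and Theorem \ref{introrigid} follow.

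\section{Conventions and Notation}
\begin{enumerate}[label=(\alph*)]
\item Apart from classifying spaces, all spaces are locally compact, separable, metrizable and of finite covering dimension. Cohomology is sheaf cohomology, with real coefficients unless others are shown. For compact $Y$ we set $H_d(Y,\Q)=\operatorname{Hom}(H^d(Y,\Q),\Q)$.

\item Cohomology manifolds are taken over $\R$, in the sense of \cite[Ch.~I]{Bo}. Their components may have different dimensions. An oriented cohomology $n$-manifold $W$ has an integral $\int_W:H^n_c(W)\to\R$, compatible with open inclusions, which we extend by zero to the other degrees. For every local system $E$ of finite rank, the cup product gives Poincar\'e duality \cite[Ch.~V]{Br}
\begin{equation}\label{PD}
H^i(W,E^*)\cong H_c^{n-i}(W,E)^*.
\end{equation}
Also $H^i(W,W\setminus\{w\})=0$ for $i\ne n$ and $w\in W$. Two integrals define the same orientation if they differ by a positive factor on each component. On manifolds we use the usual normalization. Products are oriented by $\int a\times b=\int a\cdot\int b$, and $u_k\in H^k(S^k)$ has integral $1$.

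\item A \emph{flat form} is a real local system $E$ of finite rank with a nondegenerate symmetric pairing $E\otimes E\to\R$. Products of two classes with coefficients in $E$ are contracted by this pairing.

\item A symmetric form of finite rank on a real vector space $Q$ has a signature $\Sign(Q)$. For every subspace $P\subset Q$,
\begin{equation}\label{linear}
\Sign(Q)=\Sign(P)+\Sign(P^\perp\cap Q).
\end{equation}
Indeed, one may divide by the radical of $Q$, and then $R=P\cap P^\perp$ is isotropic with $R^\perp/R=P/R\oplus P^\perp/R$. A sum of two isotropic subspaces has signature zero, since on their direct sum the map $(a,b)\mapsto(a,-b)$ changes the sign of the form.

\item We use the rational $L$-classes of topological microbundles, which exist because $BSO\to BSTop$ is a rational equivalence \cite{KS}. They are natural and multiplicative under Whitney sums.

\item For a $T$-space $X$ we put $X_j=(S^{2j+1}\times X)/T$, using the diagonal action. This is a bundle $p:X_j\to\CP^j$ with fiber $X$, and it maps to $X/T$. Classes, local systems and maps defined on $X/T$ are pulled back to $X$, $X^T$ and $X_j$ without change of notation. We write $t\in H^2(\CP^j)$ for the hyperplane class. If $M$ is a closed oriented manifold, we orient the closed manifold $M_j$ by $\int_{M_j}=\int_{\CP^j}\circ\,p_!$, where $p_!$ is integration along the fiber.
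\end{enumerate}

\section{Comparison of twisted signatures and $L$-classes}\label{comparison}

\subsection{The signature of a band}
\begin{definition}
A \emph{band} is a triple $(W,h,E)$, where $W$ is an oriented cohomology manifold of dimension $2m+1$ with $m$ even, $h:W\to\R$ is a continuous function with $N=h^{-1}(0)$ compact, and $E$ is a flat form on $W$.
\end{definition}

Let $\mu\in H^1_c(W)$ be the image of the generator under
\[
H^1(\R,\R\setminus\{0\})\xrightarrow{h^*}H^1(W,W\setminus N)\to H^1_c(W).
\]
Following Novikov, we consider the symmetric form
\[
\beta(a,b)=\int_Wa\,b\,\mu,\qquad a,b\in H^m(W,E).
\]

\begin{lemma}
The form $\beta$ has finite rank.
\end{lemma}
\begin{proof}
Let $Z\subset H_c^{m+1}(W,E)$ be the image of the map $b\mapsto b\mu$. By (\ref{PD}), the radical of $\beta$ is the kernel of this map. By symmetry it is also the annihilator of $Z$. The quotient by the radical is therefore isomorphic both to $Z$ and, by (\ref{PD}) again, to $Z^*$. A vector space isomorphic to its dual is finite-dimensional.
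\end{proof}

We write $\Sign(W,h,E)$ for the signature of $\beta$. It depends on $h$ only through $\mu$. The next lemma is Novikov's argument, arranged so that $N$ can be an arbitrary compact set.

\begin{lemma}\label{shrink}
If $W'\subset W$ is an open neighborhood of $N$, then
\[
\Sign(W',h,E)=\Sign(W,h,E).
\]
\end{lemma}
\begin{proof}
Let $C_+=\{h\ge0\}$ and $C_-=\{h\le 0\}$. This closed cover has a Mayer--Vietoris sequence
\[
H^m_c(C_-,E)\oplus H^m_c(C_+,E)\to H^m(N,E)\xrightarrow{\delta}H_c^{m+1}(W,E),
\]
and a similar one with real coefficients. We choose the sign of $\delta$ so that $\delta(1)=\mu$. On $H^m(N,E)$ consider the symmetric form
\[
\gamma(a,b)=\int_W\delta(ab).
\]
It is the same for $W$ and $W'$, because $\delta$ commutes with extension by zero. If $b\in H^m(W,E)$, then
\begin{equation}\label{module}
\gamma(a,b|_N)=\int_W\delta(a)\,b.
\end{equation}
Thus $\beta$ is the pullback of $\gamma$. Let $P\subset P'$ be the images of $H^m(W,E)$ and $H^m(W',E)$ in $H^m(N,E)$. The form $\gamma$ has finite rank on $P'$, and we must show that $\Sign(P)=\Sign(P')$.

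Let $I_\pm$ be the image of $H^m_c(C_\pm,E)$ in $H^m(N,E)$. These subspaces are isotropic, since the product of two of their elements extends with compact support to $C_\pm$ and so is killed by $\delta$. By (\ref{module}) and (\ref{PD}),
\[
P^\perp=\ker\delta=I_-+I_+.
\]
Let $A_\pm\supset I_\pm$ be the image of $H^m(C_\pm\cap W',E)$. The ordinary Mayer--Vietoris sequence of $W'$ gives $P'=A_-\cap A_+$. If $a_\pm\in I_\pm$ and $a_-+a_+\in P'$, then each of $a_-$ and $a_+$ lies in both $A_-$ and $A_+$. Hence
\[
P^\perp\cap P'=(I_-\cap P')+(I_+\cap P').
\]
This space has signature zero, and (\ref{linear}) finishes the proof.
\end{proof}

\subsection{Signatures of maps to spheres}
Let $k=4r+1$ with $r\geq1$. We use Gromov's hypersurface, which is recalled in the Appendix. It consists of a closed oriented manifold $\Sigma$ of dimension $k-1$, a flat form $E$ on $\Sigma$, and an orientation-preserving open embedding $\Sigma\times\R\subset S^k\setminus\{*\}$. By Theorem \ref{gromov}, there is a nonzero rational number $c_k$ such that
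\begin{equation}\label{twisted}
\Sign(N,g^*E)=c_k\int_NL(N)\,g^*\omega
\end{equation}
for every closed oriented topological manifold $N$ of dimension $4l\ge8$ and every map $g:N\to\Sigma$. Here $\omega\in H^{k-1}(\Sigma)$ has integral $1$. We fix these data for each $k$.

\begin{definition}\label{sigma}
Let $X$ be a compact oriented cohomology manifold with components $X_\alpha$, and let $f:X\to S^k$ be continuous. On $W_\alpha=X_\alpha\cap f^{-1}(\Sigma\times\R)$ write $f=(g,h)$. We set
\[
\sigma_k(X,f)=\frac1{c_k}\sum_{\dim X_\alpha\equiv1\ (4)}\Sign(W_\alpha,h,g^*E),
\]
where $\dim X_\alpha$ is the dimension as a cohomology manifold.
\end{definition}

\begin{theorem}\label{manifold}
Let $X$ be a closed oriented topological manifold whose components have dimension at least $6$. Then
\[
\sigma_k(X,f)=\int_XL(X)\,f^*u_k.
\]
\end{theorem}
\begin{proof}
We may assume that $X$ is connected. Both sides vanish unless $\dim X\equiv1\pmod4$, so let $\dim X=4l+1\ge9$. Put $W=f^{-1}(\Sigma\times\R)$. By topological transversality \cite[Essay~III]{KS}, we can change $h$ on a compact set so that $N=h^{-1}(0)$ is a closed submanifold with a bicollar on which $h$ is the collar coordinate. This does not change $\mu$. Orient $N$ by $\int_Na=\int_Wa\mu$. Lemma \ref{shrink}, applied to the bicollar, and (\ref{twisted}) give
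\[
\Sign(W,h,g^*E)=\Sign(N,g^*E)=c_k\int_WL(W)\,g^*\omega\,\mu.
\]
The extension by zero of $g^*\omega\,\mu$ to $X$ is $f^*u_k$.
\end{proof}

\begin{lemma}\label{homotopy}
For every compact oriented cohomology manifold $X$, the number $\sigma_k(X,f)$ depends only on the homotopy class of $f$. If the covering dimension of $X$ is at most $2k-2$, there is a unique linear map $\ell_X:H^k(X,\Q)\to\Q$ such that
\[
\ell_X(f^*u_k)=\sigma_k(X,f)\quad\text{for all }f:X\to S^k.
\]
\end{lemma}
\begin{proof}
For the first statement it suffices to compare $f$ with a uniformly close map $f'$. Let $f_s$ be the geodesic homotopy between them, and put
\[
W'=f^{-1}(\Sigma\times(-2,2)),\qquad K=f^{-1}(\Sigma\times[-1,1]).
\]
If $f'$ is close enough, then $f_s(W')\subset\Sigma\times\R$ and $f_s^{-1}(\Sigma\times\{0\})\subset K$ for all $s$. By Lemma \ref{shrink}, both signatures can be computed on $W'$. There the two flat forms are isomorphic, being pulled back by homotopic maps. The two classes $\mu$ already agree in $H^1(W',W'\setminus K)$, and $K$ is compact. So the signatures are equal.

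In the stated range of dimensions, the homotopy classes of maps $X\to S^k$ form the cohomotopy group $\pi^k(X)$ \cite{Sp}. The sum of $f_1$ and $f_2$ is obtained by deforming $(f_1,f_2)$ into $S^k\vee S^k$ and folding. After this deformation, the preimage of $\Sigma\times\R$ under the sum is the disjoint union of its preimages under $f_1$ and $f_2$. Hence $\sigma_k(X,-)$ is a homomorphism. Finally, $f\mapsto f^*u_k$ induces an isomorphism $\pi^k(X)\otimes\Q\cong H^k(X,\Q)$. This is Serre's theorem \cite{Se} for finite polyhedra, and it passes to $X$ by taking the limit over nerves of dimension at most $2k-2$.
\end{proof}

\subsection{$L$-classes of cohomology manifolds}
\begin{definition}\label{Lclass}
Let $X$ be a compact oriented cohomology manifold of covering dimension $D$. Let $k$ be the least integer with $k\ge D+6$ and $k\equiv1\pmod 4$. For $0\le d\le D$, define $L_d(X)\in H_d(X,\Q)$ by
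\[
\langle x,L_d(X)\rangle=\ell_{X\times S^{k-d}}(x\times u_{k-d}),\qquad x\in H^d(X,\Q).
\]
We put $L_*(X)=\sum_dL_d(X)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{introclass}]
The product $X\times S^{k-d}$ has covering dimension at most $2k-6$, so Lemma \ref{homotopy} applies. The definition uses only the topology and the orientation of $X$. If $X$ is a manifold, every component of $X\times S^{k-d}$ has dimension at least $6$. Theorem \ref{manifold} and $L(S^{k-d})=1$ then give $\langle x,L_d(X)\rangle=\int_XL(X)\,x$.
\end{proof}

\section{Explicit formula for localization}\label{localization}
In this section $T$ acts continuously on a closed oriented topological manifold $M$ of dimension $n$. We use two classical facts about such actions.

\begin{theorem}[{\cite{CF}, \cite[Chs.~V, VI]{Bo}, \cite[\S1.7]{P}}]
The fixed point set $F$ is a compact cohomology manifold. It has finitely many components $F_\alpha$, each orientable and of dimension $n_\alpha=n-2q_\alpha$ for an integer $q_\alpha\geq0$. The orbit space $M/T$ has covering dimension at most $n$.
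\end{theorem}

\subsection{Localization in the cohomology of $M_j$}
We need Borel's localization theorem in the following form.

\begin{lemma}\label{borel}
Let $U\subset M$ be open and invariant, let $V=U\cap F$, and let $E$ be a real local system of finite rank on $U/T$. Then restriction
\[
H^i(U_j,E)\to H^i(V_j,E)=H^i(\CP^j\times V,E)
\]
is an isomorphism for $n<i<2j$.
\end{lemma}
\begin{proof}
Compute $H^*(U_j,V_j;E)$ by the Leray spectral sequence of the proper map $U_j\to U/T$. The relative direct image sheaves have zero stalks over $V$. Over any other orbit the fiber is the quotient of $S^{2j+1}$ by a finite subgroup of $T$, so its real cohomology lies in degrees $0$ and $2j+1$. Since $U/T$ has dimension at most $n$, the relative groups vanish for $n<i\le2j$.
\end{proof}

Fix $j\ge1$ and $J$ with $2J>n+2j$. Setting $t=1$ identifies $H^{n+2j}(F_J)$ with the sum of the groups $H^r(F)$ with $r\equiv n\pmod2$. Lemma \ref{borel} gives a linear form
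\begin{equation}\label{functional}
\varphi:\bigoplus_{r\equiv n\ (2)}H^r(F)=H^{n+2j}(F_J)\cong H^{n+2j}(M_J)\to H^{n+2j}(M_j)\xrightarrow{\int}\R.
\end{equation}

\subsection{Orientation of the fixed point set}
Let $z\in F_\alpha$. The bundle pair $(M_J,(M\setminus\{z\})_J)$ has a Thom class of degree $n$, which restricts to the local orientation of $M$ at $z$ on each fiber. Let $\theta_z\in H^n(M_J)$ be its image, so that $p_!\theta_z=1$. The restriction of $\theta_z$ to $F_J$ comes from the pair $\CP^J\times(F,F\setminus\{z\})$. Since $H^*(F,F\setminus\{z\})$ is concentrated in degree $n_\alpha$, we have
\[
\theta_z|_{F_J}=t^{q_\alpha}o_z,\qquad o_z\in H^{n_\alpha}(F_\alpha).
\]
It follows that
\begin{equation}\label{one}
\varphi(o_z)=\int_{M_j}t^j\theta_z=1.
\end{equation}
The space $H^{n_\alpha}(F_\alpha)$ is one-dimensional. So (\ref{one}) shows that $o_z$ is nonzero and independent of $z\in F_\alpha$. By naturality it is also independent of $J$.

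\begin{definition}\label{orientation}
We orient $F_\alpha$ by the condition $\int_{F_\alpha}o_z=1$.
\end{definition}

\begin{remark}
For a smooth action this is the usual orientation. It is the one for which the normal bundle is oriented by the complex structure with positive weights.
\end{remark}

For an integer $\lambda\ge1$, let $M^{(\lambda)}$ denote $M$ with $g\in T$ acting as $g^\lambda$. Raising homogeneous coordinates to the power $\lambda$ defines a map $\psi_\lambda:\CP^j\to\CP^j$ with $\psi_\lambda^*t=\lambda t$. It lifts to a self-map of $S^{2j+1}$ which intertwines $g$ and $g^\lambda$. Therefore
\begin{equation}\label{pullback}
M^{(\lambda)}_j\cong\psi_\lambda^*M_j
\end{equation}
as bundles over $\CP^j$, compatibly with the maps to $M/T$.

\begin{lemma}\label{same}
The actions $M$ and $M^{(\lambda)}$ have the same orbit space and the same oriented fixed point set.
\end{lemma}
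\begin{proof}
The orbits are the same. By (\ref{pullback}) and naturality of the Thom class, passing to $M^{(\lambda)}$ multiplies $o_z$ by $\lambda^{q_\alpha}>0$.
\end{proof}

\subsection{Signatures of the Borel construction}
\begin{theorem}\label{borelsignature}
Assume that $n$ is odd, $j>n$, and $n+2j\equiv1\pmod4$. Then for every map $f:M/T\to S^k$,
\[
\sigma_k(M_j,f)=\sigma_k(F,f).
\]
\end{theorem}
\begin{proof}
Write $n+2j=2m+1$. Then $m$ is even and $n<m<2j$. Let $U\subset M$ be the preimage of $\Sigma\times\R$, and put $V=U\cap F$ and $V_\alpha=U\cap F_\alpha$. The flat form $E$ and the class $\mu$ are defined on $U/T$. They pull back compatibly along the proper maps from $U_J$, $U_j$ and $V$.

By Lemma \ref{borel}, the K\"unneth formula and $n<m<2j$, restriction gives compatible isomorphisms
\begin{equation}\label{identify}
H^m(U_J,E)\cong H^m(U_j,E)\cong\bigoplus_{r\text{ even}}H^r(V,E)\,t^{(m-r)/2}.
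\end{equation}
We set $t=1$ and write $H^{ev}(V,E)$ for the last space.

Let $a,b\in H^{ev}(V,E)$, with lifts $\tilde a,\tilde b\in H^m(U_J,E)$. The class $\tilde a\tilde b\mu\in H_c^{n+2j}(U_J)$ extends by zero to $M_J$. Its restriction to $F_J$ is, at $t=1$, the extension by zero of $ab\mu$ from $V$ to $F$. By (\ref{functional}), the form of the band $U_j$ is therefore
\[
\beta(a,b)=\varphi(ab\mu).
\]
The components of $F$ have odd dimension. By Poincar\'e duality on $F$, there is $y\in H^{ev}(F)$ such that $\varphi(w)=\int_Fyw$ for all $w\in H^{odd}(F)$. By (\ref{one}) and Definition \ref{orientation}, the degree zero part of $y$ is $1$. Thus $y-1$ is nilpotent, and $y$ has an invertible square root in $H^{ev}(F)$. Multiplication by this square root is an automorphism of $H^{ev}(V,E)$ which identifies $\beta$ with
\begin{equation}\label{standard}
(a,b)\mapsto\sum_\alpha\int_{V_\alpha}ab\mu.
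\end{equation}
In particular, (\ref{standard}) has finite rank.

On $V_\alpha$, the form (\ref{standard}) pairs degree $r$ only with degree $n_\alpha-1-r$. The degrees below $(n_\alpha-1)/2$ span an isotropic subspace, and so do the degrees above it. Together they contribute zero to the signature. The middle degree occurs in $H^{ev}$ exactly when $n_\alpha\equiv1\pmod4$, and then it contributes the signature of the band $V_\alpha$. Summing over $\alpha$ and dividing by $c_k$ proves the theorem.
\end{proof}

\section{Orbit space $M/T$}\label{orbit}

\subsection{Identification of the classes of $M$ and $F$}
For $x\in H^*(M/T,\Q)$, define rational numbers $a_i(x)$ by
\[
p_!(L^T(M)\,x)=\sum_{i\ge0}a_i(x)\,t^i.
\]
By naturality, $a_i(x)$ can be computed on $M_j$ for any $j\ge i$. In particular,
\[
a_0(x)=\int_ML(M)\,x=\langle x,\pi_*L_*(M)\rangle.
\]

\begin{theorem}\label{spherical}
For every map $f:M/T\to S^k$, with $k=4r+1$ and $r\geq 1$,
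\[
a_0(f^*u_k)=\sigma_k(F,f),\qquad a_i(f^*u_k)=0\quad\text{for }i>0.
\]
\end{theorem}
\begin{proof}
We may assume that $M$ is connected, of dimension $n$. Write $a_i=a_i(f^*u_k)$. For degree reasons $a_i=0$ unless
\begin{equation}\label{parity}
n+2i\equiv1\pmod4.
\end{equation}
If $n$ is even, all $a_i$ vanish. So does $\sigma_k(F,f)$, since all $n_\alpha$ are even. Let $n$ be odd, and choose $j>n+3$ with $n+2j\equiv1\pmod4$.

The tangent microbundle of $M_j^{(\lambda)}$ is the Whitney sum of the vertical one and $p^*\tau_{\CP^j}$. A splitting is given by parallel transport in the Hopf bundle along short geodesics. By (\ref{pullback}),
\[
\int_{M_j^{(\lambda)}}L(M_j^{(\lambda)})\,f^*u_k=\sum_{i=0}^ja_i\,b_{j,i}\,\lambda^i,
\qquad b_{j,i}=\int_{\CP^j}t^iL(\CP^j).
\]
By Theorem \ref{manifold}, the left side is $\sigma_k(M_j^{(\lambda)},f)$. Theorem \ref{borelsignature} for the action $M^{(\lambda)}$, together with Lemma \ref{same}, now gives
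\begin{equation}\label{polynomial}
\sum_{i=0}^ja_i\,b_{j,i}\,\lambda^i=\sigma_k(F,f)\qquad\text{for all }\lambda\ge1.
\end{equation}
Hence (\ref{polynomial}) is an identity of polynomials in $\lambda$.

We have $L(\CP^j)=(t/\tanh t)^{j+1}$. The substitution $s=\tanh t$ in the residue shows that $b_{j,i}$ is the coefficient of $s^j$ in
\[
\frac{(\operatorname{artanh}s)^i}{1-s^2}.
\]
Thus $b_{j,i}>0$ when $i\le j$ and $i\equiv j\pmod2$, and $b_{j,0}$ is $1$ for even $j$ and $0$ for odd $j$. Condition (\ref{parity}) says precisely that $i\equiv j\pmod 2$. So (\ref{polynomial}) gives $a_i=0$ for $0<i\le j$, and $j$ can be taken arbitrarily large.

The constant term gives $a_0b_{j,0}=\sigma_k(F,f)$. For even $j$ this is the first assertion. For odd $j$ it says that $\sigma_k(F,f)=0$, while $a_0=0$ by (\ref{parity}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{intromain} and \ref{introrigid}]
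Let $x\in H^d(M/T,\Q)$, and let $D$ be the covering dimension of $F$. If $d\le D$, take the integer $k$ used for $F$ in Definition \ref{Lclass}. Otherwise take any $k\ge d+6$ with $k\equiv1\pmod4$. In both cases
\begin{equation}\label{evaluate}
\langle x,\pi_*L_*(F)\rangle=\ell_{F\times S^{k-d}}(x|_F\times u_{k-d}),
\end{equation}
since in the second case $x|_F=0$.

Let $M'=M\times S^{k-d}$, with trivial action on the sphere, and put $x'=x\times u_{k-d}$. The fixed point set of $M'$ is $F'=F\times S^{k-d}$. The Thom classes of $M'$ are $\theta_z\times u_{k-d}$, so $F'$ has the product orientation. Since $L(S^{k-d})=1$, we have $a_i(x')=a_i(x)$ for all $i$.

The space $M'/T$ is compact, so $x'$ is pulled back from a finite polyhedron. As $k$ is odd, Serre's theorem \cite{Se} gives a map $f:M'/T\to S^k$ and an integer $e\ne0$ with $f^*u_k=e\,x'$. Apply Theorem \ref{spherical} to $M'$. It gives $a_i(x)=0$ for $i>0$, which is Theorem \ref{introrigid}. It also gives
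\[
e\,\langle x,\pi_*L_*(M)\rangle=\sigma_k(F',f)=e\,\ell_{F'}(x'|_{F'}).
\]
By (\ref{evaluate}), this is Theorem \ref{intromain}.
\end{proof}

\subsection{Higher signatures}
Corollary \ref{introhigher} follows at once from Theorem \ref{intromain} and the next lemma. The lemma is essentially due to Browder--Hsiang \cite{BH}; we include a proof for continuous actions.

\begin{lemma}
If $M$ is connected and $F\ne\emptyset$, then $c^*H^*(B\Gamma,\Q)\subset\pi^*H^*(M/T,\Q)$ for every map $c:M\to B\Gamma$.
\end{lemma}
\begin{proof}
It suffices to treat $\Gamma=\pi_1(M)$ and the classifying map of the universal cover $\widetilde M$. Since there is a fixed point, the orbits are null-homotopic loops. So the action lifts to an action of $T$ on $\widetilde M$, which commutes with $\Gamma$. As $T$ is compact, $\widetilde M/T$ is a proper $\Gamma$-space with quotient $M/T$.

Let $\underline E\Gamma$ be the universal proper $\Gamma$-space \cite{BCH}. There is a $\Gamma$-map $\widetilde M/T\to\underline E\Gamma$, and any two $\Gamma$-maps $\widetilde M\to\underline E\Gamma$ are $\Gamma$-homotopic. Hence the composite
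\[
M\xrightarrow{c}B\Gamma\to\underline E\Gamma/\Gamma
\]
factors through $M/T$ up to homotopy. The second map is an isomorphism on rational cohomology, because $\underline E\Gamma$ is contractible and has finite stabilizers.
\end{proof}

\section{Appendix: Twisted signatures of topological manifolds}
We recall the construction from \cite{G} that was used in Section \ref{comparison}. A flat form $E$ splits, as a vector bundle, into a positive definite part $E^+$ and a negative definite part $E^-$. Put
\[
ch_{(2)}(E)=\sum_i2^i\,ch_i\big((E^+-E^-)\otimes\C\big).
\]

\begin{theorem}[Atiyah, Lusztig, Meyer \cite{A,L,Me}]\label{meyer}
For a flat form $E$ on a closed oriented smooth manifold $N$ of dimension $4l$, the signature of the cup product on $H^{2l}(N,E)$ is
\[
\Sign(N,E)=\int_NL(N)\,ch_{(2)}(E).
\]
\end{theorem}

\begin{theorem}\label{gromov}
For $k=4r+1$, $r\geq1$, there are a closed oriented smooth hypersurface $\Sigma\subset\R^k$, a flat form $E$ on $\Sigma$, and a rational number $c_k\ne0$ for which (\ref{twisted}) holds.
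\end{theorem}
\begin{proof}
Let $S$ be a closed surface of genus two, and let $\Sigma=S\times\dots\times S$ with $2r$ factors. If $A\subset\R^{a+1}$ and $B\subset\R^{b+1}$ are closed hypersurfaces, a tubular neighborhood of $A$ gives
\[
A\times B\subset(A\times\R)\times\R^b\subset\R^{a+b+1}.
\]
By induction, $\Sigma$ embeds in $\R^k$.

A Fuchsian representation of $\pi_1(S)$ lifts to $SL_2(\R)$ and gives a flat symplectic plane bundle with Euler number $\pm1$ \cite{Mi}. Let $E$ be the exterior tensor product of $2r$ copies of it. The product of an even number of symplectic pairings is symmetric, so $E$ is a flat form. Choose a compatible complex structure on the $i$-th factor, and let $\xi_i$ be the resulting line bundle. The tensor product of these complex structures is an involution whose eigenbundles are definite of opposite signs. Hence
\[
(E^+-E^-)\otimes\C=\pm\prod_{i=1}^{2r}(\xi_i-\overline{\xi_i}).
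\]
Since $ch(\xi_i-\overline{\xi_i})=2c_1(\xi_i)$, we get $ch_{(2)}(E)=c_k\,\omega$ with $c_k\ne0$. Theorem \ref{meyer} gives (\ref{twisted}) for smooth $N$.

Both sides of (\ref{twisted}) are additive invariants of the oriented topological bordism class of $g:N\to\Sigma$. By topological transversality and the rational equivalence $BSO\to BSTop$ \cite{KS}, a nonzero multiple of this class has a smooth representative. So (\ref{twisted}) holds for topological $N$ as well.
\end{proof}

\end{document}
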